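# Sparse binary matrices lose nothing to Gaussian matrices in ℓ₁ recovery

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berinde, Gilbert, Indyk, Karloff and Strauss showed that sparse binary matrices match Gaussian matrices for sparse recovery up to a constant factor in the number of rows. Their experiments suggested that the true factor is one. We prove that there is no loss, for every guarantee that is stable in the $\ell_1$ norm.

Let $\Phi$ be a random $m\times n$ binary matrix with $C(\varepsilon)\log(en/m)$ ones per column. We show that the maximum of any $\ell_1$-Lipschitz function over the unit vectors of $\ker\Phi$ exceeds its value for a Gaussian matrix with the same number of rows by at most $\varepsilon$. No convexity is assumed, the ratio $n/m$ may grow, and the column sparsity has optimal order. The bound tolerates noise, and in that form it is tight.

Consequently, sparse matrices attain the Gaussian threshold for recovering all sparse signals at once, whatever its value, with a near-linear time decoder. They also attain both Donoho–Tanner curves for a fixed signal, including $(2+\varepsilon)k\log(n/k)$ rows when $k=o(n)$.

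## 1. Introduction

A linear sketch of a signal $x\in\mathbb R^n$ is a vector $\Phi x$, where $\Phi$ has $m<n$ rows. The standard decoder is the linear program

$$\min\|x_*\|_1\quad\text{subject to}\quad \Phi x_*=\Phi x. \tag{P1}$$

One asks that $\|x-x_*\|_1\le C\|x-x_k\|_1$, where $x_k$ keeps the $k$ largest entries of $x$. The requirement may be imposed for all signals at once, or for each fixed signal with high probability. The main costs are the number of rows and the number of nonzero entries per column. The latter governs the time to compute and update the sketch.

**Gaussian matrices.** For these the number of rows is understood very precisely. Donoho and Tanner [Don06, DT05, DT09a] located the transition for a fixed $k$-sparse signal. In the form given in [Sto09, ALMT14], it occurs at

$$m_\pm(k,n)=\min_{\tau\ge0}\big\{k(1+\tau^2)+2(n-k)\,\mathbb E(g-\tau)_+^2\big\},\qquad g\sim N(0,1).$$

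For nonnegative signals, with $x_*\ge0$ added to (P1), it occurs at $m_+(k,n)$, defined by dropping the factor 2. Both are $(2+o(1))k\log(n/k)$ as $k/n\to0$. The same works give a sufficient condition for recovering all $k$-sparse signals, in which the leading constant becomes $2e$. The drawback is that every column is dense.

**Sparse binary matrices.** Berinde, Gilbert, Indyk, Karloff and Strauss [BGIKS08] proved that (P1) works with the adjacency matrix of an unbalanced expander. This gives $O(k\log(n/k))$ rows with $O(\log(n/k))$ ones per column. Indyk and Ružić [IR08] gave a near-linear time decoder. The constants obtained from expansion are much worse than the Gaussian ones; see [BT13].

Yet in the experiments of [BGIKS08], matrices with eight ones per column followed both Donoho–Tanner curves. The authors suggested that sparse and Gaussian matrices project polytopes in the same way. Donoho and Tanner [DT09b] included these matrices in their empirical study of universality.

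**Universality.** Bayati, Lelarge and Montanari [BLM15] and Oymak and Tropp [OT18] proved that the fixed-signal transition is shared by broad classes of matrices with independent entries. Korada and Montanari [KM11] compared free energies of sparse and dense models. For structured matrices there are universality theorems for first-order methods and strongly convex estimators [DSL22, GJKP26].

These results do not give exact recovery with the matrices of [BGIKS08]. Nor do they give the Gaussian threshold for all signals, where the set that the kernel must avoid is not convex. For such sets [OT18] transfers Gordon's sufficient condition, which is not tight in general.

| Paper | Matrix | Column sparsity | All/Each | Number of rows |
|---|---|---|---|---|
| [BGIKS08, IR08] | binary | $O(\log(n/k))$ | A | constant × Gaussian |
| [BLM15, OT18] | independent entries | dense | E | $(1+\varepsilon)$ × Gaussian, for $k=\Theta(n)$ |
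| This paper | binary | $O(\log(n/k))$ | E | $(1+\varepsilon)$ × Gaussian, also for $k=o(n)$ |
| This paper | binary | $O(\log(n/k))$ | A | same as Gaussian, with the null space constant larger by $\varepsilon$ |

### 1.1. Our results

Throughout, $\Phi$ is an $m\times n$ matrix whose columns are independent and uniform among the 0–1 vectors with exactly $d$ ones. The matrix $G$ has the same size and independent standard Gaussian entries. Put

$$u=\log(en/m),\qquad \mathbb S=\{h\in\mathbb R^n:\|h\|_1=1\}.$$

The rows of $\Phi$ add up to $d\mathbf 1$, so every vector in $\ker\Phi$ sums to zero. We therefore compare $\ker\Phi$ with $\mathcal N=\ker G\cap\mathbf 1^\perp$. For a continuous function $f$ on $\mathbb S$ let

$$\mu(f)=\mathbb E\max_{h\in\mathcal N\cap\mathbb S}f(h).$$

Any upper bound known for $\ker G$ also bounds $\mu(f)$.

**Theorem 1.** *For every $\varepsilon\in(0,1/2)$ there is $C=C(\varepsilon)$ with the following property. Let $m\le(1-\varepsilon)n$ and $Cu\le d\le m/2$. Let $f:\mathbb S\to\mathbb R$ be 1-Lipschitz for the $\ell_1$ norm. Then, with probability at least $1-1/m$:*

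*(a) every $h\in\mathbb S$ satisfies*
$$f(h)\le\mu(f)+\varepsilon+C\,\frac{\|\Phi h\|_1}{\sqrt{du}};$$

*(b) some $h\in\mathbb S$ satisfies $f(h)\ge\mu(f)-\varepsilon$ and $\|\Phi h\|_1\le\varepsilon\sqrt{du}$.*

The constant does not depend on $f$, $m$ or $n$. Taking $f$ to be minus the distance to a set shows that $\ker\Phi$ avoids any given subset of $\mathbb S$ that the Gaussian kernel avoids with a margin. The scale $\sqrt{du}$ is the typical size of $\|\Phi h\|_1$ when $h$ has $m/u$ entries of equal magnitude and random signs. For $d=\Theta(u)$ it has order $d$, which is the noise scale of [BGIKS08].

The first application concerns all signals at once. Let

$$\alpha=\mathbb E\max\{\|h_S\|_1:\ h\in\mathcal N\cap\mathbb S,\ |S|\le k\}$$

be the Gaussian null space constant.

**Theorem 2.** *Let $m,n,d$ be as in Theorem 1, and suppose $\alpha\le 1/2-2\varepsilon$. With probability at least $1-1/m$, for every $x$, every solution of (P1) satisfies*

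$$\|x-x_*\|_1\le\frac{2}{1-2\alpha-2\varepsilon}\,\|x-x_k\|_1 .$$

*If $d=\lceil Cu\rceil$, then on the same event an algorithm given $\Phi x+e$, a bound $r_0\ge\|x\|_1$ and an integer $J$ returns $\hat x$ with*

$$\|x-\hat x\|_1=O_\varepsilon\big(\|x-x_k\|_1+\|e\|_1/d+2^{-J}r_0\big)$$

*in $O_\varepsilon(Jnu\log n)$ operations.*

**Corollary 3.** *Let $m/n\to\delta\in(0,1)$. Suppose that, with probability tending to one, (P1) with the matrix $G$ recovers all $\rho'n$-sparse vectors. Then for every $\rho<\rho'$ and every sufficiently large constant $d$, with probability tending to one, (P1) with the matrix $\Phi$ recovers all $\rho n$-sparse vectors.*

Thus sparse projections of the cross-polytope are asymptotically at least as neighborly as Gaussian ones. The second application concerns the two curves in the experiments of [BGIKS08].

**Theorem 4.** *For every $\varepsilon\in(0,1/2)$ there is $C'$ such that the following holds. If*

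$$(1+\varepsilon)\,m_\pm(k,n)\le m\le(1-\varepsilon)n\qquad\text{and}\qquad C'u\le d\le m/2,$$

*then any fixed $k$-sparse $x$ is the unique solution of (P1) with probability at least $1-1/m$. The same holds for nonnegative signals and the nonnegative program, with $m_+$ in place of $m_\pm$.*

The order of $d$ in Theorem 1 cannot be lowered (Section 5.3). The converse has one limitation: part (b) produces a vector with small image, which need not lie in the kernel. It shows that no bound better than $\mu(f)$ holds with a noise coefficient that stays bounded as $d/u$ grows. We do not prove that noiseless recovery fails beyond the Gaussian threshold.

The proof separates the entries of a vector by size.

- Expansion shows that the very large entries of a near-kernel vector carry little mass (Section 2).
- The very small entries have too much entropy for a union bound. We show that any set of such tails is mapped, by either matrix, approximately onto the same Euclidean ball.
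- The remaining entries have entropy $O(m)$, so a Lindeberg replacement applies to them (Section 3).

Section 4 shows that the very large entries cannot help a vector enter the kernel, and completes the proof.

## 2. Expanders and near-kernel vectors

### 2.1. Notation

Put $s=m/u$ and $p=d/m$. The phrase "$d/u$ is large" means that $d/u$ exceeds a constant depending only on the parameters fixed earlier. Since $m\ge s\ge 2d/u$, the numbers $m$ and $s$ are then large too.

On $\mathbb R^m$ we use the averaged norms $|w|_q=(m^{-1}\sum_i|w_i|^q)^{1/q}$. Let $\Pi$ subtract from a vector in $\mathbb R^m$ its mean, and put

$$\Psi=\Pi\Phi/\sqrt{p(1-p)}.$$

The entries of $\Psi$ are $(\Phi_{ij}-p)/\sqrt{p(1-p)}$. They have mean zero, variance one and magnitude at most $p^{-1/2}$. Note that

$$|\Psi(\sqrt s\,h)|_1=\frac{\|\Pi\Phi h\|_1}{\sqrt{du(1-p)}}\le\frac{3\|\Phi h\|_1}{\sqrt{du}}. \tag{2.1}$$

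There are at most $(2e(1+n/a))^a$ integer vectors of $\ell_1$ norm at most $a$. Also $\log(en/s)=u+\log u\le 2u$. Hence, for $\Lambda>0$,

$$\#\{v\in\mathbb Z^n:\|v\|_1\le\Lambda s\}\le\exp\big(\Lambda m(4+\log_+(1/\Lambda))\big). \tag{2.2}$$

This also bounds the number of supports of size at most $\Lambda s$.

### 2.2. Upper and lower bounds

**Lemma 5.** *There is an absolute $C_0\ge1$ such that, with probability at least $1-e^{-m}$, every $x$ satisfies $|\Psi x|_1\le C_0(\|x\|_2+\|x\|_1/\sqrt s)$.*

*Proof.* Let $X$ be a column of $\Psi$ and let $y\in\{\pm1\}^m$. Hoeffding's inequality for sampling without replacement gives $\mathbb Ee^{\theta\langle X,y\rangle}\le e^{\theta^2m}$. So for a Euclidean unit vector $x$,

$$\Pr(\langle y,\Psi x\rangle>Lm)\le e^{-L^2m/4}.$$

Take a union bound over $y$, over supports of size $\lceil s\rceil$, and over a $1/2$-net for each support. There are $e^{O(m)}$ choices. We obtain $|\Psi x|_1\le C_0\|x\|_2$ for all $\lceil s\rceil$-sparse $x$.

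Now split a general $x$ into blocks of $\lceil s\rceil$ entries in decreasing order of magnitude. The Euclidean norms of the blocks sum to at most $\|x\|_2+\|x\|_1/\sqrt s$. ∎

Let $t=\lceil m/(200d)\rceil$. Write $x=x^\sharp+x^\flat$, where $x^\sharp$ keeps the $t$ largest entries of $x$.

**Proposition 6.** *There is an absolute $R_0$ such that, if $d/u$ is large, then with probability at least $1-1/(2m)$ the conclusion of Lemma 5 holds and every $x$ satisfies*

$$\sqrt p\,\|x^\sharp\|_1+\|x^\flat\|_2\le R_0\big(|\Psi x|_1+\|x\|_1/\sqrt s\big).$$

*Proof.* **The largest entries.** We first check that every $j\le t$ columns together meet at least $3dj/4$ rows. This is trivial for $j=1$. For $2\le j\le t$ we have $q:=8ejd/m\le1/e$.

Expose the ones of $j$ given columns in turn. Each falls in an occupied row with conditional probability at most $2jd/m$. So expansion fails for these columns with probability at most $q^{jd/4}$. Since $\binom nj\le(8ed\,e^u/q)^j$, the total failure probability for large $d/u$ is at most

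$$\sum_{j=2}^t q^{jd/8}\le\sum_{j\ge2}\frac{8e^2jd}{m}\,e^{-jd/8}\le\frac1{4m}.$$

The RIP-1 theorem of [BGIKS08] says that expansion by $(1-\epsilon)d$ on sets of size at most $t$ implies $\|\Phi v\|_1\ge(1-2\epsilon)d\|v\|_1$ for $t$-sparse $v$. Thus $\|\Phi x^\sharp\|_1\ge d\|x^\sharp\|_1/2$.

The vector $\Phi x^\sharp$ has at most $td\le m/2$ nonzero entries, so subtracting a constant vector cannot lower its $\ell_1$ norm. Hence $|\Psi x^\sharp|_1\ge\sqrt p\|x^\sharp\|_1/2$. By Lemma 5,

$$\sqrt p\,\|x^\sharp\|_1\le2|\Psi x|_1+2C_0\big(\|x^\flat\|_2+\|x\|_1/\sqrt s\big). \tag{2.3}$$

**The other entries.** It remains to exclude, for some absolute $\theta\le1/4$, vectors with

$$\|x^\flat\|_2=1\qquad\text{and}\qquad |\Psi x|_1+\|x\|_1/\sqrt s\le\theta.$$

Round the entries of such an $x$ toward zero to multiples of $1/\sqrt s$, obtaining $\tilde x$. Then $\|x-\tilde x\|_2^2\le\theta$, so Lemma 5 gives $|\Psi\tilde x|_1\le3C_0\sqrt\theta$. Let $a$ be the restriction of $\tilde x$ to the support of $x^\flat$. By (2.3), $\sqrt p\|x^\sharp\|_1\le6C_0$. Since $\|a\|_\infty\le\|x^\sharp\|_1/t$,

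$$1/2\le\|a\|_2\le1,\qquad \|a\|_\infty\le1200\,C_0\sqrt p. \tag{2.4}$$

Now fix any $\tilde x$ having a restriction $a$ that satisfies (2.4). Condition on the columns outside the support of $a$. Then $\Psi\tilde x=w+\Psi a$ with $w$ fixed.

A coordinate $Y$ of $\Psi a$ is centered, with $\mathbb EY^2\ge1/4$ and $\mathbb EY^4\le3+\|a\|_\infty^2/p=O(1)$. By Hölder's inequality, $\mathbb E|Y|$ is bounded below. Also $\mathbb E|w_i+Y|\ge\mathbb E|Y|/2$. So $\mathbb E|\Psi\tilde x|_1\ge2c$ for an absolute $c>0$.

Moving a single one in column $j$ changes $|\Psi\tilde x|_1$ by at most $2|a_j|/(m\sqrt{p(1-p)})$. Over all the ones, the squares of these bounds sum to at most $8/m$. Azuma's inequality gives

$$\Pr(|\Psi\tilde x|_1\le c)\le e^{-c^2m/16}.$$

By (2.2) with $\Lambda=\theta$, a union bound covers all possible $\tilde x$ once $\theta$ is small. Requiring also $3C_0\sqrt\theta<c$ finishes the proof. ∎

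## 3. Flat vectors

For $K>0$ define the set of *flat* vectors

$$\mathcal F_K=\{x:\|x\|_1\le K\sqrt s,\ \|x\|_\infty\le K/\sqrt s\}=K\mathcal F_1 .$$

For $\kappa\le1$, call an $m\times n$ matrix *$\kappa$-admissible* if its entries are i.i.d. with mean zero and variance one, and are either Gaussian or bounded by $\kappa\sqrt s$.

Let $\Phi'$ have independent Bernoulli($p$) entries, and put $\Psi'_{ij}=(\Phi'_{ij}-p)/\sqrt{p(1-p)}$. Then $\Psi'$ is $\sqrt{u/d}$-admissible.

### 3.1. Preliminary estimates

Call a random variable $\xi$ *$\gamma$-small* if $\mathbb E\exp(\sqrt u\,|\xi|/\gamma)\le4e^u$.

**Lemma 7.** *Let $\xi\in\mathbb R^n$ have independent $\gamma$-small coordinates, and let $L>0$. With probability at least $1-e^{-Lm}$, for all $K$ and all $x\in\mathcal F_K$,*

$$|\langle\xi,x\rangle|/\sqrt m\le K\gamma(L+4).$$

*Proof.* Put $\xi'_j=(|\xi_j|-3\gamma\sqrt u)_+$. Then

$$\mathbb E\exp(\sqrt u\,\xi'_j/\gamma)\le1+4e^{-2u}\le1+m/n.$$

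By Markov's inequality, $\sum_j\xi'_j\le(L+1)m\gamma/\sqrt u$ with probability at least $1-e^{-Lm}$. Now use $|\langle\xi,x\rangle|\le3\gamma\sqrt u\|x\|_1+\|x\|_\infty\sum_j\xi'_j$ and $su=m$. ∎

**Lemma 8.** *Let $A$ be $\kappa$-admissible, and let $X$ be one of its columns.*

*(i) With probability at least $1-e^{-m}$, for all $K$, all $x\in\mathcal F_K$ and all $I\subseteq[m]$,*
$$\frac1m\sum_{i\in I}|(Ax)_i|\le7K\max\big(\sqrt{|I|/m},\kappa\big).$$
*In particular $|Ax|_1\le7K$.*

*(ii) Given $\lambda,\gamma>0$, the following holds for all sufficiently small $\kappa$. For each $y$ with $\|y\|_\infty\le\lambda$, the variable $\langle X,y\rangle/\sqrt m$ can be coupled with an $N(0,|y|_2^2)$ variable so that their difference is $\gamma$-small.*

*(iii) If $d\ge u$, then $\Psi$ and $\Psi'$ can be coupled, independently across columns, so that with probability at least $1-e^{-m}$, for all $K$ and all $x\in\mathcal F_K$,*
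$$|(\Psi-\Pi\Psi')x|_1\le6K(u/d)^{1/4}.$$

*Proof.* (i) Let $y\in\{0,\pm1\}^m$ and $\gamma=\max(|y|_2,\kappa)$. The summands of $\sqrt u\langle X,y\rangle/(\gamma\sqrt m)$ are centered, are Gaussian or bounded by one, and have total variance at most $u$. So $\langle X,y\rangle/\sqrt m$ is $\gamma$-small. Apply Lemma 7 with $L=3$, and take a union bound over $y$.

(ii) The Gaussian case is immediate. Otherwise, split the rows into $\lfloor u\rfloor$ blocks of size at most $3s$. Then $\sqrt u\langle X,y\rangle/\sqrt m$ is the sum of the independent block sums $\sum_iy_iX_i/\sqrt s$. Each block sum has variance at most $3\lambda^2$ and summands bounded by $\lambda\kappa$.

By the central limit theorem, a block sum can be coupled with a centered Gaussian of the same variance so that their difference $D$ tends to zero in probability, uniformly as $\kappa\to0$. Both variables have uniformly bounded exponential moments of every fixed order. Hence $\mathbb Ee^{|D|/\gamma}\le e$ for small $\kappa$. Couple the blocks independently and multiply these bounds.

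(iii) For each column, order the rows at random and draw $N\sim\mathrm{Bin}(m,p)$. Put the ones of $\Phi$ in the first $d$ rows and those of $\Phi'$ in the first $N$ rows.

Fix $y\in\{\pm1\}^m$. A coordinate $\xi$ of $(\Psi-\Pi\Psi')^{T}y/\sqrt m$ is, up to sign, a sum of $|N-d|$ entries of $\Pi y$ sampled without replacement, divided by $\sqrt{d(1-p)}$. Hoeffding's inequality gives

$$\mathbb E[e^{\theta\xi}\mid N]\le e^{\theta^2|N-d|/d}.$$

Take $\gamma=(u/d)^{1/4}$ and $\theta=\pm\sqrt u/\gamma$. Then $\chi:=\theta^2/d=\sqrt{u/d}\le1$, and $\mathbb Ee^{\chi|N-d|}\le2e^{\chi^2d}=2e^u$. So $\xi$ is $\gamma$-small. Apply Lemma 7 with $L=2$, and take a union bound over $y$. ∎

### 3.2. Universality on arbitrary flat sets

For a nonempty $T\subseteq\mathbb R^n$, a vector $w\in\mathbb R^m$ and a 1-Lipschitz function $\varphi:\mathbb R\to[0,1]$, define

$$Z(A)=\inf_{x\in T}\frac1m\sum_{i=1}^m\varphi\big((Ax+w)_i\big).$$

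**Theorem 9.** *For all $K\ge1$ and $\eta\in(0,1)$ there is $\kappa>0$ such that the following holds. For all $T\subseteq\mathcal F_K$, $w$ and $\varphi$, there is a number $z$ such that every $\kappa$-admissible $A$ satisfies*

$$\Pr(|Z(A)-z|>\eta)\le5e^{-\eta^2m/200}.$$

Section 4 relies on the exponent being independent of $K$. Step 2 below is a version of the Dvoretzky–Milman theorem on random projections, without convexity. Step 3 is Lindeberg's method for a soft minimum, as in [Cha06, KM11].

*Proof.* Put $\eta_1=\eta/20$ and $\zeta=\eta_1/(20K)$. The deterministic estimates below are made on the event of Lemma 8(i).

**Step 1: heads and tails.** Let $J=\lceil K/\eta_1\rceil$. We use thresholds $\eta_1=\tau_0>\tau_1>\dots>\tau_J$, which are chosen in Step 2 and depend only on $K$ and $\eta$.

For each $x\in T$ pick a level $l<J$ such that the entries with $\tau_{l+1}<\sqrt s|x_j|\le\tau_l$ have $\ell_1$ mass at most $\eta_1\sqrt s$.

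- The *head* $a$ consists of the entries with $\sqrt s|x_j|>\tau_l$, rounded toward zero to multiples of $\eta_1\tau_l/(K\sqrt s)$.
- The *tail* $b$ consists of the entries with $\sqrt s|x_j|\le\tau_{l+1}$.

Rounding changes an entry by at most an $\eta_1/K$ fraction of its size, and by at most $\eta_1/\sqrt s$. So $x-a-b\in\mathcal F_{2\eta_1}$, and

$$|A(x-a-b)|_1\le14\eta_1. \tag{3.1}$$

By (2.2) there are at most $e^{L_lm}$ heads at level $l$, where $L_l$ depends on $K,\eta,\tau_l$ but not on $\tau_{l+1}$. Let $T_{l,a}$ be the set of tails that occur with level $l$ and head $a$. Define

$$r_{l,a}=\mathbb E\sup_{b\in T_{l,a}}\langle g,b\rangle/\sqrt m,$$

where $g$ is standard Gaussian in $\mathbb R^n$. Integrating Lemma 7 with $\gamma=1$ gives $0\le r_{l,a}\le5K$.

**Step 2: the tails fill a ball.** Let

$$\mathcal Y=\{y\in\zeta\mathbb Z^m:\ \|y\|_\infty\le1/\zeta,\ |y|_2\le1\}.$$

By truncation and rounding, every $y$ with $|y|_2\le1$ is within $2\zeta$ of $\mathcal Y$ in the norm $|\cdot|_1$.

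*Claim.* Outside an event of probability $2e^{-m}$, for every $(l,a)$, the sets $AT_{l,a}$ and $r_{l,a}\mathcal Y$ are within Hausdorff distance $\eta_1$ in $|\cdot|_1$.

To prove the claim, put $\sigma(y_0)=(1-|y_0|_2^2)^{1/2}$ and consider the pairs $(y,\sigma)$ of the forms

$$(y_0,0),\qquad(y_0,\sigma(y_0)),\qquad(y_0+\zeta\omega,\sigma(y_0)),\qquad y_0\in\mathcal Y,\ \omega\in\{\pm1\}^m.$$

There are at most $e^{Lm}$ such pairs, with $L=L(\zeta)$. Let $g'\in\mathbb R^n$ be standard Gaussian and independent of $A$. Define

$$H_{l,a}(y,\sigma)=\sup_{b\in T_{l,a}}\Big(\frac{\langle y,Ab\rangle}m+\sigma\frac{\langle g',b\rangle}{\sqrt m}\Big).$$

Fix a pair and put $v=(|y|_2^2+\sigma^2)^{1/2}\le2$. Let $\gamma=\zeta^2/(K(L+5))$. For small $\kappa$, Lemma 8(ii) lets us write

$$A^Ty/\sqrt m+\sigma g'=vg+\xi,$$

where $g$ is standard Gaussian and $\xi$ has independent $\gamma$-small coordinates. By Lemma 7, with probability at least $1-e^{-(L+1)m}$, we have $|\langle\xi,b\rangle|/\sqrt m\le\zeta^2$ for all $b\in\mathcal F_K$.

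Tails at level $l$ satisfy $\|b\|_2^2\le K\tau_{l+1}$. By Gaussian concentration, $\sup_{b\in T_{l,a}}\langle g,b\rangle/\sqrt m$ differs from $r_{l,a}$ by more than $\zeta^2$ with probability at most

$$2\exp\big(-\zeta^4m/(2K\tau_{l+1})\big).$$

Choose $\tau_{l+1}$ so that this is at most $e^{-(L_l+L+1)m}/J$. A union bound now shows that, with probability at least $1-2e^{-m}$, for all pairs and all $(l,a)$,

$$\Big|H_{l,a}(y,\sigma)-r_{l,a}\sqrt{|y|_2^2+\sigma^2}\Big|\le3\zeta^2. \tag{3.2}$$

Assume (3.2), fix $(l,a)$, and write $r=r_{l,a}$. For $b\in T_{l,a}$, duality shows that the $|\cdot|_1$-distance from $Ab$ to the ball $\{|\cdot|_2\le r\}$ equals

$$\max_{\|y\|_\infty\le1}\big(\langle y,Ab\rangle/m-r|y|_2\big).$$

Rounding $y$ toward zero into $\mathcal Y$ bounds this by $3\zeta^2+7K\zeta$. So $Ab$ is within $3\zeta^2+7K\zeta+2\zeta r\le\eta_1$ of $r\mathcal Y$.

Conversely, let $y_0\in\mathcal Y$, and choose $b\in T_{l,a}$ attaining $H_{l,a}(y_0,\sigma(y_0))$ up to $\zeta^2$. Its value is at least $r-4\zeta^2$. Compare this with (3.2) for the pair $(y_0+\zeta\omega,\sigma(y_0))$:

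$$\zeta\frac{\langle\omega,Ab\rangle}m\le r\sqrt{1+2\zeta\frac{\langle\omega,y_0\rangle}m+\zeta^2}-r+7\zeta^2\le\zeta r\frac{\langle\omega,y_0\rangle}m+\Big(\frac r2+7\Big)\zeta^2 .$$

This holds for every sign vector $\omega$. Hence $|Ab-ry_0|_1\le10K\zeta\le\eta_1$, and the claim follows.

**Step 3: replacement.** By (3.1) and the claim, $Z(A)$ is within $15\eta_1$ of

$$Z'(A)=\min_{(l,a),\ y\in\mathcal Y}\ \frac1m\sum_i\varphi\big((Aa+r_{l,a}y+w)_i\big).$$

This minimum ranges over a deterministic set of size at most $e^{L'm}$, with $L'=L'(K,\eta)$. Changing one row of $A$ changes $Z'$ by at most $1/m$. So by McDiarmid's inequality,

$$\Pr(|Z'(A)-\mathbb EZ'(A)|>\eta_1)\le2e^{-2\eta_1^2m}.$$

We take $z=\mathbb EZ'(G)$. It suffices to prove $|\mathbb EZ'(A)-z|\le4\eta_1$.

Mollify $\varphi$ to a function $\tilde\varphi:\mathbb R\to[0,1]$ that is within $\eta_1$ of $\varphi$ and has three derivatives bounded in terms of $\eta$. Put $\beta=L'/\eta_1$ and

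$$F(A)=-\frac1\beta\log\sum_{(l,a),\,y}\exp\Big(-\beta\sum_i\tilde\varphi\big((Aa+r_{l,a}y+w)_i\big)\Big).$$

Then $-2\eta_1\le F/m-Z'\le\eta_1$. So it suffices to prove $|\mathbb EF(A)-\mathbb EF(G)|\le\eta_1m$.

Let $\langle\cdot\rangle_A$ denote the average over $(l,a,y)$ with weights proportional to the terms of this sum. Differentiation and Hölder's inequality give

$$|\partial_{ij}^3F(A)|\le C_1\langle|a_j|^3\rangle_A,$$

with $C_1=C_1(K,\eta)$. Since $\tilde\varphi$ takes values in $[0,1]$, an arbitrary change in one entry of $A$ changes each normalized weight by a factor of at most $e^{2\beta}$.

Let $A^\nu$ take each entry independently from $A$ with probability $\nu$, and from $G$ otherwise. The derivative $\frac d{d\nu}\mathbb EF(A^\nu)$ is the sum, over entries, of the expected effect of switching that entry from $G$ to $A$. Expand each effect to second order about zero. The first two moments agree, and the third absolute moments are at most $2\kappa\sqrt s$ when $A$ is not Gaussian. Therefore

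$$\Big|\frac d{d\nu}\mathbb EF(A^\nu)\Big|\le C_2\,\kappa\sqrt s\;m\,\mathbb E\Big\langle\sum_j|a_j|^3\Big\rangle_{A^\nu}\le C_2K^3\kappa\,m,$$

where $C_2=C_2(K,\eta)$. The last step uses $a\in\mathcal F_K$. Taking $\kappa$ small completes the proof. ∎

## 4. Comparing the kernels

### 4.1. A few large entries do not help

**Lemma 10.** *For all $c_1\in(0,1)$ and $R\ge1$ there is $c_2\in(0,1)$ such that the following holds for large $m$. Suppose $T$ lies in the Euclidean ball of radius $R$ and $\mathbb E\inf_{x\in T}|Gx|_2\ge c_1$. Then, for $\varphi=\min(1,|\cdot|)$ and every $w$,*

$$\Pr(Z(G)\ge c_2)\ge1/2.$$

*Proof.* For $|I|\le\theta m$, let $E_I$ be the span of $w$ and the coordinate vectors indexed by $I$. Let $D_I$ be the $|\cdot|_2$-distance from $GT$ to $E_I$. The projections of $G$ onto $E_I$ and onto $E_I^\perp$ are independent. Choosing $x\in T$ as a function of the latter gives

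$$c_1\le\mathbb ED_I+R\sqrt{\theta+1/m}.$$

So $\mathbb ED_I\ge c_1/2$ for small $\theta$ and large $m$. By Gaussian concentration,

$$\Pr(D_I\le c_1/4)\le\exp\big(-c_1^2m/(32R^2)\big).$$

There are at most $(e/\theta)^{\theta m}$ sets $I$. Hence, for small $\theta=\theta(c_1,R)$, all the $D_I$ exceed $c_1/4$ with probability at least $1/2$.

On that event, for each $x\in T$, more than $\theta m$ entries of $Gx+w$ exceed $c_1/4$ in magnitude. Otherwise their index set $I$ would have $D_I\le c_1/4$. Take $c_2=\theta c_1/4$. ∎

**Proposition 11.** *For all $c_1\in(0,1)$ and $R\ge1$ there are $c_3\in(0,1)$ and $K_0\ge1$ such that the following holds whenever $K\ge K_0$ and $d/u$ is large. Let $T\subseteq\mathcal F_K$ satisfy the hypotheses of Lemma 10, and let $A$ be $\Psi$ or $G$. With probability at least $1-e^{-c_3m}$,*

$$|A(x+x')|_1\ge c_3$$

*for all $x\in T$ and all $(s/K)$-sparse $x'$ whose support is disjoint from that of $x$.*

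*Proof.* Let $A'=\Psi'$ if $A=\Psi$, coupled as in Lemma 8(iii), and let $A'=G$ if $A=G$. Apply Theorem 9 with $\varphi=\min(1,|\cdot|)$ and $\eta=c_2/4$. Lemma 10 forces $z\ge3c_2/4$. So for every fixed $w$,

$$\Pr(Z(A')<c_2/2)\le5e^{-c_4m},\qquad c_4=c_2^2/3200. \tag{4.1}$$

Fix a set $U$ of at most $s/K$ columns, and condition on those columns of $A$ and $A'$. Let $E$ be the span of $\mathbf 1$ and the columns of $A$ in $U$. Choose a $(c_2/8)$-net, in $|\cdot|_1$, of $\{w\in E:|w|_1\le8K\}$. It needs at most $(1+128K/c_2)^{s/K+1}$ points.

If $x$ vanishes on $U$, then $A'x$ does not involve the conditioned columns. So (4.1) applies at each net point, with the infimum restricted to such $x\in T$. By (2.2), the number of choices of $U$ and a net point is at most

$$e^{m(4+\log K)/K}\,(1+128K/c_2)^{m/K+1}.$$

Since $c_4$ does not depend on $K$, this is at most $e^{c_4m/2}/5$ for $K\ge K_0$ and large $m$. Hence, with probability at least $1-e^{-c_4m/2}$,

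$$|A'x+w|_1\ge c_2/2 \tag{4.2}$$

for all $U$, all net points $w$, and all $x\in T$ vanishing on $U$.

Assume also the events of Lemma 8(i) and (iii). Suppose that $|A(x+x')|_1<c_2/8$, and let $U$ be the support of $x'$. For large $d/u$, the vector $Ax$ is within $c_2/8$ of $A'x$ plus a multiple of $\mathbf 1$. So $|A'x+w|_1<c_2/4$ for some $w\in E$. This $w$ has $|w|_1\le7K+1\le8K$, and its nearest net point violates (4.2). Take $c_3=c_4/4$. ∎

### 4.2. Two facts about Gaussian matrices

Let $m\le(1-\varepsilon)n$. There are constants $R_1$ (absolute) and $Q=Q(\varepsilon)\ge1$ such that, with probability tending to one as $m\to\infty$ uniformly in $n$,

$$\|x\|_2\le R_1\|x\|_1/\sqrt s\qquad\text{for all }x\in\ker G, \tag{4.3}$$

$$\operatorname{dist}_{\ell_1}(x,\mathcal N)\le Q\big(\sqrt s\,|Gx|_2+|\langle\mathbf 1,x\rangle|\big)\qquad\text{for all }x\in\mathbb R^n. \tag{4.4}$$

The first is the theorem of Kashin and Garnaev–Gluskin [Kas77, GG84].

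For the second, subtract from $x$ its mean and use $|G\mathbf 1|_2\le2\sqrt n$. It then suffices to find, for each $w\in\mathbb R^m$, a preimage in $\mathbf 1^\perp$ of $\ell_1$ norm $O_\varepsilon(\sqrt s|w|_2)$.

The $\ell_1$-quotient property [FR13, Theorem 11.19] states that if a Gaussian matrix has $m$ rows and $n'\ge2m$ columns, then with probability $1-e^{-\Omega(m)}$ every $w$ has a preimage of $\ell_1$ norm $O(\|w\|_2/\sqrt{\log(en'/m)})$. If $n\ge4m$, apply it to the differences of $\lfloor n/2\rfloor$ disjoint pairs of columns of $G$.

If $n<4m$, the restriction of $G$ to $\mathbf 1^\perp$ has smallest singular value at least $\varepsilon\sqrt n/4$ with high probability. The least-squares preimage then suffices.

### 4.3. Proof of Theorem 1

Write $\mu=\mu(f)$, and let $R=\max(2R_0,R_1,1)$. The values of $f$ lie in an interval of length two. So by Markov's inequality each of the events

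$$\max_{\mathcal N\cap\mathbb S}f\le\mu+\varepsilon/2,\qquad\qquad\max_{\mathcal N\cap\mathbb S}f\ge\mu-\varepsilon/2 \tag{4.5}$$

has probability at least $\varepsilon/5$.

For $B\subseteq\mathbb S$ and parameters $\beta,K$, define

$$T(B)=\{x\in\mathcal F_K:\ \|x\|_2\le R,\ \ \|x-\sqrt s\,h\|_1\le\beta\sqrt s\ \text{ for some }h\in B\}.$$

In each part we fix $\beta$ and $c_1$ first. We then take $K=\max(K_0,2R^2/\beta)$, and finally take $d/u$ large. Observe that a vector of Euclidean norm at most $R$ has at most $R^2s/K^2\le s/(2K)$ entries larger than $K/\sqrt s$ in magnitude. Their $\ell_1$ mass is at most $R^2\sqrt s/K\le\beta\sqrt s/2$.

**Part (a).** Let $\beta=\varepsilon/(16Q)$ and $c_1=\varepsilon\beta/10$. Put

$$B=\{h\in\mathbb S:\ f(h)>\mu+\varepsilon,\ |\langle\mathbf 1,h\rangle|\le\beta\}.$$

With probability at least $\varepsilon/10$, both (4.4) and the first event in (4.5) hold. Then $B$ is at $\ell_1$ distance at least $\varepsilon/4$ from $\mathcal N$, since normalizing a closer point of $\mathcal N$ would contradict (4.5). For $x\in T(B)$, inequality (4.4) gives

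$$\varepsilon/4-\beta\le Q(|Gx|_2+2\beta),$$

so $|Gx|_2\ge\beta$. Thus, if $T(B)$ is nonempty, $\mathbb E\inf_{T(B)}|Gx|_2\ge c_1$.

With probability at least $1-1/(2m)-e^{-c_3m}$, the conclusions of Propositions 6 and 11 therefore hold for $\Psi$ and $T(B)$. We show that then $|\Psi(\sqrt s\,h)|_1\ge c_3$ for all $h\in B$.

Let $v=\sqrt s\,h$. We may assume $|\Psi v|_1\le1$, so that

$$\sqrt p\,\|v^\sharp\|_1+\|v^\flat\|_2\le R.$$

Let $x'$ consist of $v^\sharp$ together with the entries of $v^\flat$ larger than $K/\sqrt s$, and let $x=v-x'$. For large $d/u$ we have

$$t\le s/(2K),\qquad \|v^\sharp\|_1\le R\sqrt{u/d}\,\sqrt s\le\beta\sqrt s/2.$$

So $x'$ is $(s/K)$-sparse and $x\in T(B)$. Proposition 11 gives $|\Psi v|_1\ge c_3$.

Now take any $h\in\mathbb S$ with $f(h)>\mu+\varepsilon$. If $h\in B$, then $\|\Phi h\|_1\ge c_3\sqrt{du}/3$ by (2.1). Otherwise $\|\Phi h\|_1\ge d|\langle\mathbf 1,h\rangle|\ge\beta\sqrt{du}$. Since $f(h)-\mu\le2$, part (a) holds for $C\ge\max(6/c_3,2/\beta)$.

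**Part (b).** Let $\beta=c_1=\varepsilon/(100C_0)$ and

$$B=\{h\in\mathbb S\cap\mathbf 1^\perp:\ f(h)\ge\mu-\varepsilon/2\}.$$

With probability at least $\varepsilon/10$, both (4.3) and the second event in (4.5) hold. Then some $h\in B\cap\ker G$ splits as $\sqrt s\,h=x+x'$, with $x\in T(B)$ and with $x'$ an $(s/K)$-sparse vector of disjoint support. So the conclusion of Proposition 11 for $A=G$ fails with probability at least $\varepsilon/10>e^{-c_3m}$. Its hypothesis must be false:

$$\mathbb E\inf_{x\in T(B)}|Gx|_2<\beta.$$

Let $M=(7K/\beta)^2$. Apply Theorem 9 to $T(B)$ with $w=0$, $\varphi=\min(1,|\cdot|/M)$ and $\eta=\beta/M$. Since $\Pr(Z(G)\le2\beta/M)\ge1/2$, we have $z\le3\beta/M$. So, with probability $1-e^{-\Omega_\varepsilon(m)}$, the events of Lemmas 5 and 8 hold and some $x\in T(B)$ satisfies

$$\frac1m\sum_i\min\big(M,|(\Psi'x)_i|\big)\le5\beta.$$

At most $m/M$ entries of $\Psi'x$ exceed $M$. By Lemma 8(i) they contribute at most $\beta$ to $|\Psi'x|_1$. Hence $|\Psi'x|_1\le6\beta$, and Lemma 8(iii) gives $|\Psi x|_1\le13\beta$.

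Let $h\in B$ be a vector witnessing $x\in T(B)$. Subtract from $x$ its mean, obtaining $\bar x\in\mathbf 1^\perp$. The subtracted vector has $\ell_1$ norm at most $\beta\sqrt s$ and Euclidean norm at most $\beta$. By Lemma 5,

$$|\Psi\bar x|_1\le15C_0\beta,\qquad\|\bar x-\sqrt s\,h\|_1\le2\beta\sqrt s.$$

Put $h'=\bar x/\|\bar x\|_1$. Then $\|h'-h\|_1\le4\beta$, so $f(h')\ge\mu-\varepsilon$. Also $\Phi h'=\Pi\Phi h'$, so the equality in (2.1) gives

$$\|\Phi h'\|_1\le\frac{15C_0\beta}{1-2\beta}\sqrt{du}\le\varepsilon\sqrt{du}.$$

The total failure probability for the two parts is $1/(2m)+e^{-\Omega_\varepsilon(m)}\le1/m$. ∎

## 5. LP decoding

### 5.1. All signals

*Proof of Theorem 2.* Apply Theorem 1 to $f(h)=\max_{|S|\le k}\|h_S\|_1$, and put $\lambda=2C/\sqrt{du}$. For all $h$ and all $|S|\le k$,

$$2\|h_S\|_1\le2(\alpha+\varepsilon)\|h\|_1+\lambda\|\Phi h\|_1.$$

Take $S$ to be the support of $x_k$. The triangle inequality gives

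$$\|x+h\|_1\ge\|x\|_1-2\|x-x_k\|_1+(1-2\alpha-2\varepsilon)\|h\|_1-\lambda\|\Phi h\|_1. \tag{5.1}$$

The first assertion is the case $h=x_*-x$.

For the algorithm we use the standard device of restarting a first-order method. Given $y=\Phi x+e$, let

$$F(v)=\|v\|_1+\lambda\|\Phi v-y\|_1,\qquad \Delta=\|x-x_k\|_1+\lambda\|e\|_1 .$$

By (5.1), $F(v)-F(x)\ge2\varepsilon\|v-x\|_1-2\Delta$.

The function $F$ is convex, with $\ell_1$ Lipschitz constant $L=1+\lambda d=O_\varepsilon(1)$. On an $\ell_1$ ball of radius $r$, $N$ steps of mirror descent minimize such a function to within $O(Lr\sqrt{\log n/N})$ [NY83]. Each step costs $O(nd)$ operations. So if the ball contains $x$, then $O_\varepsilon(\log n)$ steps give a point $v$ with $F(v)\le F(x)+\varepsilon r/2$. This point satisfies $\|v-x\|_1\le r/4+\Delta/\varepsilon$.

Start with center zero and radius $r_0$. In each of $J$ rounds, move the center to $v$ and halve the radius. As long as $r\ge4\Delta/\varepsilon$, the next ball contains $x$. After the first radius $r<4\Delta/\varepsilon$, the center moves by at most $2r$ in total. The final error is therefore $O(\Delta/\varepsilon+2^{-J}r_0)$. ∎

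*Proof of Corollary 3.* Let $k=\lfloor\rho n\rfloor$ and $k'=\lfloor\rho'n\rfloor$. If $G$ recovers all $k'$-sparse vectors, then the $k'$ largest entries of any $h\in\ker G\cap\mathbb S$ have mass at most $1/2$. The other entries then have mass at least $1/2$, so each of the $k'$ largest is at least $1/(2n)$. Hence

$$\alpha\le\frac12-\frac{k'-k}{2n}+o(1).$$

Theorem 2 applies with a fixed $\varepsilon$, and $u$ is bounded. ∎

### 5.2. A fixed signal

We use Gordon's theorem [Gor88]. If a closed subset of the Euclidean sphere has Gaussian width $W<\sqrt{m-1}$, then $\ker G$ misses it with probability at least $1-\exp(-(\sqrt{m-1}-W)^2/2)$. The width computation is that of [Sto09, ALMT14], with a margin added.

*Proof of Theorem 4.* Let $S$ be a set of size $k$ containing the support of $x$. Let $\sigma\in\{\pm1\}^S$ agree with the signs of $x$, with $\sigma=\mathbf 1$ in the nonnegative case. For $\Lambda\ge1$ put

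$$P(h)=\sum_{j\in S}\sigma_jh_j+\sum_{j\notin S}\max(h_j,-\Lambda h_j).$$

We have $\|x+h\|_1\ge\|x\|_1+P(h)$ in the signed case when $\Lambda=1$. In the nonnegative case this holds for every $\Lambda$, provided $x+h\ge0$. So it suffices to show that $P>0$ on $\ker\Phi\cap\mathbb S$.

Let $\gamma=\varepsilon/20$, and let $W$ be the width of $\{h:\|h\|_2=1,\ P(h)\le\gamma\|h\|_1\}$. Fix $\tau_0\ge0$ and put $\tau=\tau_0/(1-\gamma)$. On this set,

$$\langle g,h\rangle\le\langle g,h\rangle-\tau P(h)+\gamma\tau\|h\|_1\le\sum_j\omega_j|h_j|\le\|\omega\|_2,$$

where

$$\omega_j=\begin{cases}|g_j-\tau\sigma_j|+\gamma\tau,&j\in S,\\ (g_j-\tau_0)_++(-g_j-\Lambda\tau_0)_+,&j\notin S.\end{cases}$$

Therefore

$$W^2\le\Big(\frac{1+\gamma}{1-\gamma}\Big)^2\Big[k(1+\tau_0^2)+(n-k)\big(\mathbb E(g_1-\tau_0)_+^2+\mathbb E(g_1-\Lambda\tau_0)_+^2\big)\Big].$$

In the signed case the best $\tau_0$ makes the bracket equal to $m_\pm$.

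In the nonnegative case let $\tau_0$ be the larger of $\sqrt\gamma$ and the minimizer in the definition of $m_+$. Choose $\Lambda=\Lambda(\varepsilon)$ with $e^{-(\Lambda-1)^2\gamma/2}\le\gamma$. For $a\ge0$ we have

$$\mathbb E(g_1-\tau_0-a)_+^2\le e^{-a^2/2}\,\mathbb E(g_1-\tau_0)_+^2,$$

so the bracket is at most $(1+\gamma)m_+$.

In both cases $W^2\le(1-\varepsilon/3)m$. The function $f=-P/\Lambda$ is 1-Lipschitz, and Gordon's theorem gives $\mu(f)\le-\gamma/(2\Lambda)$ for large $m$. Theorem 1(a), with accuracy $\gamma/(4\Lambda)$, shows that $f<0$ on $\ker\Phi\cap\mathbb S$. ∎

### 5.3. The column sparsity

Lower bounds of order $\log(n/k)$ on column sparsity go back to Nachin [Nac10]. Here is the argument in our setting.

Suppose a matrix has $d$ nonzero entries per column. Fix a small $\theta$ with $\theta m\ge2d$. A random set of $\theta m$ rows contains the support of a given column with probability at least $(\theta/2)^d$. If $d\le u/(2\log(2/\theta))$, some such set therefore contains the supports of at least $ne^{-u/2}$ columns.

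If (P1) recovers all $k$-sparse vectors with an $m'\times n'$ matrix and $n'\ge2m'$, then $k=O(m'/\log(en'/m'))$ [FR13, Chapter 10]. Applied to our submatrix, this gives $k=O(\theta m/u)$. Gaussian matrices reach $k=\Omega(m/u)$ with $\alpha\le1/4$. So Theorem 1 fails when $d/u$ is a sufficiently small constant.

## 6. Conclusion

With $O(\log(n/m))$ ones per column, a random binary matrix provides every $\ell_1$-stable guarantee of a Gaussian matrix of the same size, up to an arbitrarily small margin. Fast updates, fast encoding and near-linear time decoding thus cost nothing in the leading constant of the sketch length. Theorem 1 concerns the kernel itself, so it applies equally to weighted programs, structured supports and other null space conditions.

Three questions remain.

1. Can the vector in Theorem 1(b) be taken in $\ker\Phi$?
2. How does $C(\varepsilon)$ really grow? The separation of scales in Theorem 9 makes our bound very large, whereas the experiments of [BGIKS08] needed only $d=8$.
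3. Can an explicit family of matrices achieve Theorem 2?

## References

[ALMT14] D. Amelunxen, M. Lotz, M. McCoy, J. Tropp. Living on the edge: phase transitions in convex programs with random data. *Inf. Inference* 3, 2014.

[BGIKS08] R. Berinde, A. Gilbert, P. Indyk, H. Karloff, M. Strauss. Combining geometry and combinatorics: a unified approach to sparse signal recovery. arXiv:0804.4666.

[BLM15] M. Bayati, M. Lelarge, A. Montanari. Universality in polytope phase transitions and message passing algorithms. *Ann. Appl. Probab.* 25, 2015.

[BT13] B. Bah, J. Tanner. Vanishingly sparse matrices and expander graphs, with application to compressed sensing. *IEEE Trans. Inf. Theory* 59, 2013.

[Cha06] S. Chatterjee. A generalization of the Lindeberg principle. *Ann. Probab.* 34, 2006.

[Don06] D. Donoho. High-dimensional centrally symmetric polytopes with neighborliness proportional to dimension. *Discrete Comput. Geom.* 35, 2006.

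[DSL22] R. Dudeja, S. Sen, Y. Lu. Spectral universality of regularized linear regression with nearly deterministic sensing matrices. arXiv:2208.02753.

[DT05] D. Donoho, J. Tanner. Neighborliness of randomly projected simplices in high dimensions. *Proc. Natl. Acad. Sci.* 102, 2005.

[DT09a] D. Donoho, J. Tanner. Counting faces of randomly projected polytopes when the projection radically lowers dimension. *J. Amer. Math. Soc.* 22, 2009.

[DT09b] D. Donoho, J. Tanner. Observed universality of phase transitions in high-dimensional geometry, with implications for modern data analysis and signal processing. *Phil. Trans. R. Soc. A* 367, 2009.

[FR13] S. Foucart, H. Rauhut. *A Mathematical Introduction to Compressive Sensing.* Birkhäuser, 2013.

[GG84] A. Garnaev, E. Gluskin. The widths of a Euclidean ball. *Dokl. Akad. Nauk SSSR* 277, 1984.

[GJKP26] N. Gorini, C. Jones, D. Kunisky, L. Pesenti. Universality of first-order methods on random and deterministic matrices. arXiv:2604.11729.

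[Gor88] Y. Gordon. On Milman's inequality and random subspaces which escape through a mesh in $\mathbb R^n$. *Lecture Notes in Math.* 1317, 1988.

[IR08] P. Indyk, M. Ružić. Near-optimal sparse recovery in the $L_1$ norm. *FOCS*, 2008.

[Kas77] B. Kashin. Diameters of some finite-dimensional sets and classes of smooth functions. *Izv. Akad. Nauk SSSR Ser. Mat.* 41, 1977.

[KM11] S. Korada, A. Montanari. Applications of the Lindeberg principle in communications and statistical learning. *IEEE Trans. Inf. Theory* 57, 2011.

[Nac10] M. Nachin. *Lower bounds on the column sparsity of sparse recovery matrices.* Undergraduate thesis, MIT, 2010.

[NY83] A. Nemirovski, D. Yudin. *Problem Complexity and Method Efficiency in Optimization.* Wiley, 1983.

[OT18] S. Oymak, J. Tropp. Universality laws for randomized dimension reduction, with applications. *Inf. Inference* 7, 2018.

[Sto09] M. Stojnic. Various thresholds for $\ell_1$-optimization in compressed sensing. arXiv:0907.3666.
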